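\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\T{\mathbb{T}}
\newcommand\E{\mathbb{E}}
\renewcommand\P{\mathbb{P}}
\newcommand\one{\mathbf{1}}
\newcommand\scp[2]{\langle #1,#2\rangle}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\DeclareMathOperator{\Id}{Id}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}

\title{The dimension free endpoint for lacunary maximal functions
associated to convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bourgain and Carbery showed in 1986 that the dyadic maximal function of a
symmetric convex body is bounded on $L^p$, $p>1$, independently of the
dimension. We determine the endpoint of their theorem. For all centered convex
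bodies, the lacunary maximal function is of weak type $L\log\log L$ with an
absolute constant, and the iterated logarithm cannot be replaced by any function
of slower growth, even for symmetric bodies and dyadic radii. We also obtain the
optimal order $p/(p-1)$ for the $L^p$-norm. The upper bounds come from comparing
the averages with the resolvents of a random walk, the error being controlled by
the entropy dissipated along the heat flow.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $B\subset\R^n$ be a convex body with barycenter at the origin, and let
$(t_k)_{k\in\Z}$ be positive numbers with $t_{k+1}\ge 2t_k$. The associated
lacunary maximal function is
\[
 M_Bf(x):=\sup_{k\in\Z}\frac1{|B|}\int_B|f(x+t_ky)|\dd y .
\]
It is called dyadic if $t_k=2^k$. Allowing all radii $t>0$ gives the full
Hardy--Littlewood maximal function of $B$.

For $p>1$, dimension free bounds are by now well understood. After Stein's
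theorem for Euclidean balls (see \cite{ss}), Bourgain \cite{bou} and Carbery
\cite{car} proved such bounds for all symmetric bodies: for $p>3/2$ in the case
of the full operator, and for every $p>1$ in the dyadic case. The full operator
was then treated for all $p>1$ by M\"uller \cite{mue} for $\ell^q$-balls with
$q<\infty$, by Bourgain \cite{cube} for cubes, and by Mirek, Niksi\'nski, Szarek
and Wr\'obel \cite{mnsw} for unconditional bodies. Wang \cite{wang} recently
covered all centered bodies, with a constant $\exp(C/(p-1))$.

Much less is known at $p=1$. Stein and Str\"omberg \cite{ss} bounded the weak
type $(1,1)$ constant of the full operator of a symmetric body by $Cn\log n$,
and raised the question of dimension free weak type bounds. Aldaz \cite{ald}
showed that there is none for cubes; for Euclidean balls see \cite{sps}. His
example needs many radii of comparable size, so it says nothing about $M_B$.
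For lacunary radii, the general bound is $C\log n$, due to Men\'arguez and Soria
\cite{ms} (see also \cite{nt}). This leaves the question of what the dimension
free endpoint of the Bourgain--Carbery theorem is. The next two theorems answer
it.

\begin{theo}\label{th:one}
There is an absolute constant $C$ such that for all $n$, $B$ and $(t_k)$ as
above, every measurable $f$ and every $\lambda>0$,
\begin{equation}\label{eq:main}
 |\{M_Bf>\lambda\}|\le C\int_{\R^n}\frac{|f|}{\lambda}
 \log\log\Big(e^e+\frac{|f|}{\lambda}\Big)\dd x .
\end{equation}
\end{theo}

\begin{theo}\label{th:two}
Let $t_k=2^k$. There is an absolute constant $c>0$ such that for every
sufficiently large $A$, one can find $n$, a symmetric convex body
$B\subset\R^n$ and a function $0\le f\le A$ with $0<\|f\|_1<\infty$ and
\[
 |\{M_Bf>1\}|\ge c\,(\log\log A)\,\|f\|_1 .
\]
\end{theo}

Thus, if \eqref{eq:main} holds for all symmetric bodies with a nondecreasing
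function $\Psi(s)$ in place of $C\log\log(e^e+s)$, then
$\Psi(s)\ge c\log\log s$ for large $s$. In particular, there is no dimension
free weak type $(1,1)$ bound. The iterated logarithm does not, however, affect
the $L^p$-norms.

\begin{theo}\label{th:three}
With an absolute constant $C$, we have
$\|M_Bf\|_p\le C\frac{p}{p-1}\|f\|_p$ for $1<p<\infty$.
\end{theo}

This order is optimal already for $n=1$ and $t_k=2^k$, as $f=\one_{[0,1]}$
shows. We do not determine the corresponding endpoint for the full operator.

Let us describe the method. Stein and Str\"omberg dominated averages over
Euclidean balls by averages of a semigroup, to which the Hopf maximal theorem
applies. For a general body, it is natural to try a random walk whose jumps are
uniformly distributed in the dilates $t_kB$. The difficulty is that a jump of
size $t_k$ is preceded by smaller jumps, which blur the kernel. One can slow the
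walk down so that, with probability bounded below, it skips the $\ell$ scales
just below $t_k$. This costs a factor $\ell$. For the blur to be harmless on the
level of kernels, the cube requires $\ell\approx\log n$.

In Section~\ref{sec:stab} we estimate the effect of the blur on the function
instead. Summed over all scales, it is at most $C2^{-\ell/8}$ times the entropy
of $f$, so $\ell\approx\log\log\|f\|_\infty$ suffices. The one deep input is an
integration by parts formula of Wang, quoted as Lemma~\ref{lem:wang}. In
Section~\ref{sec:res} we prove a pointwise form of the maximal inequality for
the walk. It lets us add up the pieces of $f$ of different sizes without loss,
and gives Theorems~\ref{th:one} and~\ref{th:three}. A splitting of $f$ by size
also underlies the $L\log\log L$ estimates of Seeger, Tao and Wright \cite{stw}
for singular measures in a fixed dimension. Theorem~\ref{th:two} is proved in
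Section~\ref{sec:opt}. As in \cite{ald}, the test function is periodic and of
product form, but here the body is constructed to fit the function.

Throughout, $C$ and $c$ denote positive absolute constants, and $|\Lambda|$ is
the total mass of a measure $\Lambda$. We write $P_\tau$ for convolution with
the centered Gaussian measure of covariance $\tau\Id$. In
Sections~\ref{sec:stab} and~\ref{sec:res}, $X$ is a log-concave random vector
with mean zero and covariance $\Id$, the law of $t_kX$ is $\mu_k$, and
\[
 Mf:=\max_{k\in I}\mu_k*|f|
\]
for a finite interval $I\subset\Z$, to which all indices $j,k$ there belong. By
a linear change of variables and monotone convergence, it suffices to prove
Theorems~\ref{th:one} and~\ref{th:three} for $M$ and for nonnegative
$f\in L^1\cap L^\infty$. So both theorems hold for all centered log-concave
probability densities as well.

\section{Stability under small jumps}\label{sec:stab}

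Fix $1\le p\le2$ and $a>0$. Put $\psi(v):=(v+a)^{2-p}$ for $v\ge0$, and define
$\Phi$ by $\Phi''=1/\psi$ and $\Phi(0)=\Phi'(0)=0$. Then
\begin{equation}\label{eq:Phi}
 \Phi(v)\le v\log(1+v/a)\quad\text{if }p=1,\qquad
 \Phi(v)\le\frac{v^p}{p(p-1)}\quad\text{if }p>1 .
\end{equation}
We compare nonnegative functions by means of
\[
 \varrho(F,G):=\big\|(F+a)^{p/2}-(G+a)^{p/2}\big\|_2 .
\]
This section is devoted to the following estimate.

\begin{prop}\label{prop:stab}
Let $0<\delta\le1/4$, and let $\nu_k$ be probability measures with
$\int zz^{\mathsf T}\dd\nu_k(z)\le\delta^2t_k^2\Id$. Then for nonnegative
$f\in L^1\cap L^\infty$,
\[
 \sum_k\varrho(\mu_k*f,\ \mu_k*\nu_k*f)^2\le C\delta^{1/4}\int\Phi(f)\dd x .
\]
\end{prop}

We will join the two functions by paths. If $F_s(x)\ge0$ is continuous for
$s\in[s_0,s_1]$ and $C^1$ in the interior, Minkowski's inequality gives
\begin{equation}\label{eq:path}
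 \varrho(F_{s_0},F_{s_1})\le\int_{s_0}^{s_1}
 \Big(\int\frac{|\partial_sF_s|^2}{\psi(F_s)}\dd x\Big)^{1/2}\dd s .
\end{equation}
The speed of our paths is controlled by
\[
 D_f(\tau):=\int\frac{|\nabla P_\tau f|^2}{\psi(P_\tau f)}\dd x .
\]

\begin{lemma}\label{lem:diss}
For nonnegative $f\in L^1\cap L^\infty$ and every probability measure $\nu$, we
have $D_{\nu*f}\le D_f$. Moreover, $D_f$ is nonincreasing and
\[
 \int_0^\infty D_f(\tau)\dd\tau\le2\int\Phi(f)\dd x .
\]
\end{lemma}

\begin{proof}
Since $\psi$ is positive and concave, $(\xi,v)\mapsto|\xi|^2/\psi(v)$ is jointly
convex. Jensen's inequality gives $D_{\nu*f}\le D_f$, and Gaussian $\nu$ yields
the monotonicity. For $\tau>0$, integration by parts shows that
\[
 \frac{\dd}{\dd\tau}\int\Phi(P_\tau f)\dd x=-\frac12D_f(\tau).
\]
It remains to note that $0\le\int\Phi(P_\tau f)\le\int\Phi(f)$.
\end{proof}

Next, we quote the result of Wang.

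\begin{lemma}[{\cite[(3.83) and (3.84)]{wang}}]\label{lem:wang}
Let $X$ be log-concave with mean zero and covariance $\Id$, and let $G$ be an
independent standard Gaussian vector. For $R\ge2$, put $Y=X+R^{-1}G$. There is a
square integrable $\R^n$-valued random vector $g$, measurable with respect to
$Y$, such that
\[
 \E\,\Delta u(Y)=\E\scp{g}{\nabla u(Y)}
\]
for all $u\in C^2(\R^n)$ with $u$, $\nabla u$, $D^2u$ bounded, and
\[
 \|\E\,gg^{\mathsf T}\|_{\rm op}\le R\exp\big(C\sqrt{\log(eR)}\big).
\]
\end{lemma}

Gaussian integration by parts alone would give the bound $R^2$. We only use that
the bound is at most $CR^{3/2}$.

\begin{lemma}\label{lem:heat}
Let $0<\delta\le1/4$ and $\sigma_k:=\delta t_k^2$. For nonnegative
$f\in L^1\cap L^\infty$,
\[
 \varrho(\mu_k*f,\ \mu_k*P_{\sigma_k}f)^2\le
 C\delta^{1/8}\int_0^{\sigma_k}\Big(\frac{\tau}{t_k^2}\Big)^{1/8}
 D_f(\tau/2)\dd\tau .
\]
\end{lemma}

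\begin{proof}
Write $t=t_k$ and $F_\tau=\mu_k*P_\tau f$. The function $F_0=\mu_k*f$ is bounded
and uniformly continuous, so $F_\tau\to F_0$ as $\tau\to0$. Fix
$0<\tau\le\sigma_k$, and put $h=P_{\tau/2}f$ and $Y=tX+\sqrt{\tau/2}\,G$. Then
\[
 F_\tau(x)=\E\,h(x-Y),\qquad \partial_\tau F_\tau(x)=\tfrac12\E\,\Delta h(x-Y).
\]
We apply Lemma~\ref{lem:wang} with $R=t\sqrt{2/\tau}\ge2$ and rescale by $t$.
This gives a random vector $g$, independent of the choice of $x$, with
\[
 \partial_\tau F_\tau(x)=-\tfrac12\E\scp{g}{\nabla h(x-Y)},\qquad
 \|\E\,gg^{\mathsf T}\|_{\rm op}\le K:=Ct^{-1/2}\tau^{-3/4}.
\]
Let $\varphi$ be real, bounded and compactly supported. Testing against unit
vectors and using the Cauchy--Schwarz inequality, we get
\[
 \big|\E[g\,\varphi(y+Y)]\big|^2\le K\,\E\,\varphi(y+Y)^2
\]
for every $y$. Hence
\begin{align*}
 \Big|\int\varphi\,\partial_\tau F_\tau\dd x\Big|^2
 &=\frac14\Big|\int\scp{\nabla h(y)}{\E[g\,\varphi(y+Y)]}\dd y\Big|^2\\
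 &\le K\,D_f(\tau/2)\int\psi(h(y))\,\E\,\varphi(y+Y)^2\dd y\\
 &= K\,D_f(\tau/2)\int\varphi(x)^2\,\E\,\psi(h(x-Y))\dd x\\
 &\le K\,D_f(\tau/2)\int\varphi^2\,\psi(F_\tau)\dd x,
\end{align*}
where the last step uses the concavity of $\psi$. Taking
$\varphi=\one_S\,\partial_\tau F_\tau/\psi(F_\tau)$ with bounded sets
$S\uparrow\R^n$, we obtain
\[
 \int\frac{|\partial_\tau F_\tau|^2}{\psi(F_\tau)}\dd x
 \le Ct^{-1/2}\tau^{-3/4}D_f(\tau/2).
\]
By \eqref{eq:path} and the Cauchy--Schwarz inequality,
\[
 \varrho(F_0,F_{\sigma_k})^2\le
 C\int_0^{\sigma_k}t^{-1/4}\tau^{-7/8}\dd\tau
 \int_0^{\sigma_k}t^{-1/4}\tau^{1/8}D_f(\tau/2)\dd\tau .
\]
The first integral equals $8\delta^{1/8}$.
\end{proof}

Once $f$ has been smoothed at time $\sigma_k$, the jumps $\nu_k$ are easy to
handle.

\begin{lemma}\label{lem:jump}
Under the assumptions of Proposition~\ref{prop:stab},
\[
 \varrho(\mu_k*P_{\sigma_k}f,\ \mu_k*\nu_k*P_{\sigma_k}f)^2
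 \le\delta\,\sigma_kD_f(\sigma_k).
\]
\end{lemma}

\begin{proof}
Let $W$ and $Z$ be independent with laws $\mu_k$ and $\nu_k$. Put
$h=P_{\sigma_k}f$ and $F_s(x)=\E\,h(x-W-sZ)$ for $0\le s\le1$. By joint
convexity and the translation invariance of Lebesgue measure,
\[
 \int\frac{|\partial_sF_s|^2}{\psi(F_s)}\dd x
 \le\int\frac{\E\scp{Z}{\nabla h(y)}^2}{\psi(h(y))}\dd y
 \le\delta^2t_k^2D_f(\sigma_k).
\]
Now use \eqref{eq:path}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stab}]
We apply the triangle inequality for $\varrho$ along the chain
\[
 \mu_k*f,\qquad \mu_k*P_{\sigma_k}f,\qquad
 \mu_k*P_{\sigma_k}(\nu_k*f),\qquad \mu_k*\nu_k*f .
\]
The first and third links are estimated by Lemma~\ref{lem:heat}, together with
$D_{\nu_k*f}\le D_f$. By lacunarity,
\[
 \sum_{k:\ \sigma_k\ge\tau}(\tau/t_k^2)^{1/8}\le C\delta^{1/8}
\]
for every $\tau>0$. So the squares of these links sum to at most
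$C\delta^{1/4}\int_0^\infty D_f$. For the middle link we use
Lemma~\ref{lem:jump} and
$\sigma_kD_f(\sigma_k)\le2\int_{\sigma_k/2}^{\sigma_k}D_f$. These intervals are
disjoint, so the contribution is at most $2\delta\int_0^\infty D_f$.
Lemma~\ref{lem:diss} completes the proof.
\end{proof}

\section{The semigroup approach revisited}\label{sec:res}

We now construct measures $\nu_k$ for which the blurred averages satisfy a
maximal inequality. It is important that, off an exceptional set, the bound
consists of a small constant and an integrable function. Such bounds can be
added, whereas weak type estimates cannot be added without loss.

\begin{prop}\label{prop:res}
For every integer $\ell\ge4$ there are probability measures $\nu_k$ with
\begin{equation}\label{eq:cov}
 \int zz^{\mathsf T}\dd\nu_k(z)\le2^{-\ell}t_k^2\Id
\end{equation}
and the following property. For every nonnegative $f\in L^1$ and $a>0$, there
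are a set $\Omega$ and a function $0\le w\le a$ such that
$|\Omega|\le\|f\|_1/a$, $\|w\|_1\le\|f\|_1$ and
\begin{equation}\label{eq:point}
 \max_k\mu_k*\nu_k*f\le6(a+\ell w)\quad\text{a.e.\ outside }\Omega .
\end{equation}
\end{prop}

The jump measure of our walk and its killing rate are
\[
 \Lambda:=\sum_kc_k\mu_k,\qquad \kappa:=\min_k\beta_k,\qquad
 \text{where }c_k:=2^{-k/\ell},\quad\beta_k:=\ell c_k .
\]
The set $\Omega$ comes from the following lemma, a version of the classical
filling scheme of Chacon and Ornstein \cite{co}. Decompositions of this obstacle
type were recently used for dimension free weak type bounds of Riesz transforms
by Ouyang, Spector and Stockdale \cite{oss}.

\begin{lemma}\label{lem:fill}
For nonnegative $f\in L^1$ and $a>0$, there are $u,w\in L^1$ with $u\ge0$,
$0\le w\le a$, $\|w\|_1\le\|f\|_1$ and
\begin{equation}\label{eq:fill}
 f=w+(\kappa+|\Lambda|)u-\Lambda*u .
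\end{equation}
The set $\Omega=\{u>0\}$ satisfies $|\Omega|\le\|f\|_1/a$, and
$\Lambda*u\le w$ a.e.\ outside $\Omega$.
\end{lemma}

\begin{proof}
The map $u\mapsto(f+\Lambda*u-a)_+/(\kappa+|\Lambda|)$ is a strict contraction
of the nonnegative cone of $L^1$. Let $u$ be its fixed point, and put
$w=\min\{f+\Lambda*u,a\}$. Then \eqref{eq:fill} holds, and integrating it gives
$\|w\|_1=\|f\|_1-\kappa\|u\|_1$. On $\Omega$ we have $w=a$, which bounds
$|\Omega|$. Outside $\Omega$ we have $w=f+\Lambda*u$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:res}]
Let $b_k=\beta_k+\kappa+|\Lambda|$, and let
$\Lambda_k=\sum_{j<k-\ell}c_j\mu_j$ collect the small jumps. Define
\[
 \rho_k:=\frac{\beta_k}{b_k}\sum_{i\ge0}\Big(\frac{\Lambda}{b_k}\Big)^{*i},
 \qquad
 \nu_k:=\frac{b_k-|\Lambda_k|}{b_k}\sum_{i\ge0}
 \Big(\frac{\Lambda_k}{b_k}\Big)^{*i}.
\]
Then $\nu_k$ is a probability measure and
$|\rho_k|=\beta_k/(\beta_k+\kappa)\le1$. Since $1-2^{-1/\ell}\ge1/(2\ell)$,
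\[
 |\Lambda|-|\Lambda_k|\le\frac{2c_k}{1-2^{-1/\ell}}\le4\beta_k .
\]
Therefore $\beta_k\le b_k-|\Lambda_k|\le6\beta_k$, and consequently
$\nu_k\le6\rho_k$.

The measure $\nu_k$ is the law of a sum of independent centered jumps with law
$\Lambda_k/|\Lambda_k|$, whose number is geometric with mean
$|\Lambda_k|/(b_k-|\Lambda_k|)$. (If $\Lambda_k=0$, then $\nu_k=\delta_0$.) Its
second moment matrix is thus $\Id$ times
\[
 \frac{1}{b_k-|\Lambda_k|}\sum_{j<k-\ell}c_jt_j^2
 \le\frac{t_k^2}{\ell}\sum_{i>\ell}2^{i/\ell}4^{-i}\le2^{-\ell}t_k^2 .
\]
This proves \eqref{eq:cov}.

Take $u$, $w$ and $\Omega$ from Lemma~\ref{lem:fill}. We can write
\eqref{eq:fill} as
\[
 f=w+(b_k\delta_0-\Lambda)*u-\beta_ku,
\]
and $\rho_k*(b_k\delta_0-\Lambda)=\beta_k\delta_0$. Hence
\[
 \rho_k*f=\rho_k*w+\beta_ku-\beta_k\,\rho_k*u\le a+\beta_ku .
\]
Convolving with $\mu_k$ and using $c_k\mu_k\le\Lambda$, we arrive at
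\[
 \mu_k*\nu_k*f\le6(a+\ell c_k\,\mu_k*u)\le6(a+\ell\,\Lambda*u).
\]
Outside $\Omega$, this gives \eqref{eq:point}.
\end{proof}

Note that \eqref{eq:cov} is the hypothesis of Proposition~\ref{prop:stab} with
$\delta=2^{-\ell/2}\le1/4$.

\begin{proof}[Proof of Theorem~\ref{th:one}]
Let $f\ge0$ be in $L^1\cap L^\infty$. Fix $\ell\ge4$, and apply
Propositions~\ref{prop:stab} and~\ref{prop:res} with $p=1$ and $a=1/\ell$. With
\[
 e_k:=(\mu_k*f+a)^{1/2}-(\mu_k*\nu_k*f+a)^{1/2},
\]
we have $\mu_k*f\le2\,\mu_k*\nu_k*f+a+2e_k^2$. Put
$h=12\ell w+2\sum_ke_k^2$. Then
\begin{equation}\label{eq:step}
 Mf\le\frac{13}{\ell}+h\quad\text{a.e.\ outside }\Omega,\qquad
 |\Omega|\le\ell\|f\|_1 ,
\end{equation}
and by \eqref{eq:Phi},
\[
 \|h\|_1\le12\ell\|f\|_1+C2^{-\ell/8}\int f\log(1+\ell f)\dd x .
\]
In particular, $\|h\|_1\le C\ell\|f\|_1$ if
$f\le A_\ell:=\exp(2^{\ell/8})$.

Now let $\ell$ run through $8,16,32,\dots$, and split $f=\sum_\ell f_\ell$ with
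\[
 f_8=f\one_{\{f\le A_8\}},\qquad
 f_\ell=f\one_{\{A_{\ell/2}<f\le A_\ell\}}\quad(\ell\ge16).
\]
Wherever $f_\ell\ne0$, we have $\ell\le C\log\log(e^e+f)$. Apply
\eqref{eq:step} to each $f_\ell$ with its own parameter $\ell$, obtaining
$\Omega_\ell$ and $h_\ell$. Since $\sum_\ell13/\ell<4$, we get
$Mf\le4+\sum_\ell h_\ell$ a.e.\ outside $\bigcup_\ell\Omega_\ell$. Thus
\[
 |\{Mf>5\}|\le\sum_\ell\big(|\Omega_\ell|+\|h_\ell\|_1\big)
 \le C\sum_\ell\ell\|f_\ell\|_1\le C\int f\log\log(e^e+f)\dd x .
\]
Replacing $f$ by $5f/\lambda$ yields \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:three}]
By interpolation with $L^\infty$, we may assume $1<p\le2$. Take $\ell=4$ and put
$M'f=\max_k\mu_k*\nu_k*|f|$. Since $w\le a$, Proposition~\ref{prop:res} shows
that $|\{M'f>30a\}|\le\|f\|_1/a$ for all $a>0$. As $M'$ is a contraction on
$L^\infty$, Marcinkiewicz interpolation gives
\[
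 \|M'f\|_p^p\le\frac{C}{p-1}\|f\|_p^p .
\]
For nonnegative $f\in L^1\cap L^\infty$, put
$e_k=(\mu_k*f)^{p/2}-(\mu_k*\nu_k*f)^{p/2}$. Letting $a\to0$ in
Proposition~\ref{prop:stab}, and using \eqref{eq:Phi} and Fatou's lemma, we get
\[
 \sum_k\|e_k\|_2^2\le\frac{C}{p-1}\|f\|_p^p .
\]
The theorem follows from $(Mf)^p\le2(M'f)^p+2\sum_ke_k^2$.
\end{proof}

\section{Optimality of the iterated logarithm}\label{sec:opt}

It remains to prove Theorem~\ref{th:two}. We construct a product of log-concave
densities, with one factor for each scale, and a periodic function $f_0$. At
each of $J$ dyadic radii, about $\log J$ consecutive factors double the average
of $f_0$ on half of the space, and the other factors have no effect. So the
averages reach the same height at all these radii, but on different sets.

Let $J$ be a large integer, and put
\[
 T:=\lceil2\log_2J\rceil,\qquad N:=2^{16J},\qquad
 \varepsilon:=2^{-6J},\qquad\sigma:=\varepsilon\sqrt N=2^{2J}.
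\]
All powers of $\T=\R/2\pi\Z$ carry their Haar probability measure. On $\T^N$,
define
\[
 Z(\theta):=\varepsilon\sum_{l=1}^N\cos\theta_l,\qquad
 \omega:=e^{-\max\{Z,0\}},\qquad m:=\int\omega .
\]
By the Berry--Esseen theorem,
\begin{equation}\label{eq:be}
 |\{|Z|\le s\}|\le C(s+1)/\sigma\qquad(s\ge0).
\end{equation}
Translation by $\pi\mathbf e$, where $\mathbf e=(1,\dots,1)$, changes the sign
of $Z$. Hence
\begin{equation}\label{eq:sym}
 \omega(\theta)+\omega(\theta+\pi\mathbf e)=1+e^{-|Z(\theta)|}.
\end{equation}
Together with \eqref{eq:be}, this gives $1/2\le m\le1/2+C/\sigma\le2/3$. In
particular, $b:=m^{-T}\ge J$.

For $J\le k\le3J$ and $u\in\R^N$, let
\[
 V_k(u):=\max\big\{\tfrac12|u|^2,\ \tfrac12|u|^2+Z(2^ku)\big\}.
\]
This function is even, and it is convex because $\varepsilon4^k\le1$. Let $U_k$
be independent random vectors with densities proportional to
$e^{-V_k(u)}=e^{-|u|^2/2}\omega(2^ku)$. We use the radii $2^j$ with
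$J\le j<2J$, and denote by $q_{j,k}$ the density on $\T^N$ of $2^jU_k$ modulo
$2\pi$.

\begin{lemma}\label{lem:law}
With norms taken in $L^1(\T^N)$, we have
\[
 \|q_{j,k}-\omega(2^{k-j}\,\cdot\,)/m\|_1\le C/\sigma\quad\text{if }j\le k,
 \qquad
 \|q_{j,k}-1\|_1\le C/\sigma\quad\text{if }j>k .
\]
\end{lemma}

\begin{proof}
If $j\le k$, then $q_{j,k}$ is proportional to $\omega(2^{k-j}\theta)$ times the
periodized Gaussian density
\[
 \prod_{l=1}^N\Big(1+2\sum_{r\ge1}e^{-4^jr^2/2}\cos(r\theta_l)\Big)
 =1+O\big(Ne^{-4^J/2}\big)=1+O(1/\sigma).
\]
This proves the first estimate.

Let $j>k$. By the case just treated, the law of $2^kU_k$ modulo $2\pi$ is within
$C/\sigma$ of $\omega/m$. The image of $\omega/m$ under doubling has density
\[
 \frac{2^{-N}}{m}\sum_{s\in\{0,1\}^N}\omega(\theta+\pi s)
\]
at the point $2\theta$. Pairing $s$ with $\mathbf e-s$ and using
\eqref{eq:sym}, we see that this density is at least $1/(2m)\ge1-C/\sigma$. It
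is therefore within $C/\sigma$ of $1$ in $L^1$. Further doublings preserve Haar
measure and do not increase the total variation distance.
\end{proof}

Let $Y$ be uniformly distributed in $[-\pi2^{-T},\pi2^{-T}]^N$, and let $F$ be
its density on $\T^N$. Put $d=N(2J+1)$. For
$x=(x_J,\dots,x_{3J})\in\T^d$ and $U=(U_J,\dots,U_{3J})$, define
\[
 f_0(x):=\prod_{k=J}^{3J}F(x_k),\qquad g_j(x):=\E\,f_0(x-2^jU).
\]
Then $\int f_0=1$ and $\|f_0\|_\infty=2^{Td}\le\exp(2^{17J})$.

For $i\ge0$, let
\[
 G_i(\theta):=m^{-1}\E\,\omega\big(2^i(\theta-Y)\big).
\]
We have $\int G_i=1$ and $0\le G_i\le1/m$. If $i\ge T$, then $2^iY$ is uniformly
distributed modulo $2\pi$, so $G_i=1$. Since $g_j$ is the tensor product of the
probability densities $F*q_{j,k}$, Lemma~\ref{lem:law} yields
\begin{equation}\label{eq:approx}
 \|g_j-H_j\|_1\le CJ/\sigma,\qquad\text{where }
 H_j(x):=\prod_{i=0}^{T-1}G_i(x_{j+i}).
\end{equation}
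Clearly $\int H_j=1$ and $H_j\le b$. The next lemma says that a fixed part of
the mass of $H_j$ lies at height comparable to $b$.

\begin{lemma}\label{lem:second}
There is an absolute constant $c_0>0$ with $\int H_j^2\ge c_0b$.
\end{lemma}

\begin{proof}
Fix $0\le i<T$, and put $r=2^{i-T}$. Let $\Theta$ be uniform on $\T^N$, let $Y'$
be a copy of $Y$, with $\Theta$, $Y$, $Y'$ independent, and put
$\Theta'=\Theta+2^i(Y-Y')$. Then
\[
 m^2\int G_i^2=\E\,\omega(\Theta)\omega(\Theta')
 \ge\P\big(Z(\Theta)\le0,\ Z(\Theta')\le0\big).
\]
The difference $Z(\Theta)-Z(\Theta')$ is a sum of $N$ independent centered
terms, each bounded by $2\pi r\varepsilon$. Its variance is thus at most
$4\pi^2r^2\sigma^2$. By \eqref{eq:be} and Chebyshev's inequality,
\begin{align*}
 m^2\int G_i^2
 &\ge\tfrac12-\P\big(|Z(\Theta)|\le r^{2/3}\sigma\big)
 -\P\big(|Z(\Theta)-Z(\Theta')|>r^{2/3}\sigma\big)\\
 &\ge\tfrac12-C(r^{2/3}+1/\sigma).
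\end{align*}
We also have $\int G_i^2\ge1$. In view of the bounds on $m$,
\[
 m\int G_i^2\ge\max\big\{\tfrac12,\ 1-C(r^{2/3}+1/\sigma)\big\}
 \ge\exp\big(-2C(r^{2/3}+1/\sigma)\big).
\]
Multiplying over $0\le i<T$ proves the lemma, since
$\sum_{i<T}2^{2(i-T)/3}\le C$ and $T\le\sigma$.
\end{proof}

\begin{lemma}\label{lem:union}
The sets $E_j=\{H_j>c_0b/2\}$, $J\le j<2J$, satisfy
$|\bigcup_jE_j|\ge cJ/b$.
\end{lemma}

\begin{proof}
Since $c_0b\le\int H_j^2\le b^2|E_j|+c_0b/2$, we have $|E_j|\ge c_0/(2b)$. The
products $H_j$ and $H_{j'}$ have $(T-|j-j'|)_+$ blocks of variables in common.
Each of these contributes at most $1/m$ to $\int H_jH_{j'}$, and every other
block contributes $1$. Hence
\[
 |E_j\cap E_{j'}|\le Cb^{-2}\int H_jH_{j'}\le Cb^{-1}m^{\min\{T,|j-j'|\}} .
\]
As $m\le2/3$ and $Jm^T\le1$, it follows that
$\sum_{j,j'}|E_j\cap E_{j'}|\le CJ/b$. By the Cauchy--Schwarz inequality,
\[
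 \Big|\bigcup_jE_j\Big|\ge
 \frac{\big(\sum_j|E_j|\big)^2}{\sum_{j,j'}|E_j\cap E_{j'}|}\ge\frac{cJ}{b}.
 \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:two}]
We first replace the law of $U$ by a convex body. Put $V(u)=\sum_kV_k(u_k)$ for
$u\in\R^d$. For an integer $L>V(0)$, the set
\[
 B:=\{(u,v)\in\R^d\times\R^L:\ |v|_\infty\le1-V(u)/L\}
\]
is a symmetric convex body in dimension $n=d+L$. The $u$-marginal of its uniform
measure has density proportional to $(1-V/L)_+^L$. By dominated convergence, we
can choose $L$ so large that this marginal is within $1/\sigma$ of the law of
$U$ in total variation.

Regard $f_0$ as a periodic function on $\R^n$ that does not depend on $v$, and
let $\tilde g_j(x)$ be its average over $x+2^jB$. By \eqref{eq:approx},
$\|\tilde g_j-H_j\|_{L^1(\T^d)}\le CJ/\sigma$. Put $\lambda=c_0b/4$, which is at
least $1$ for large $J$. Lemma~\ref{lem:union} and Markov's inequality give
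\[
 \big|\{x\in\T^d:\max_j\tilde g_j(x)>\lambda\}\big|
 \ge\frac{cJ}{b}-\frac{CJ^2}{\sigma b}\ge\frac{c'J}{\lambda}
\]
for large $J$, with an absolute constant $c'>0$.

Let $Q\subset\R^n$ be a cube whose side length is a large multiple of $2\pi$,
and put $f=\lambda^{-1}f_0\one_Q$. Then $\|f\|_1=|Q|/\lambda$ and
$0\le f\le\exp(2^{17J})$. Outside a boundary layer of $Q$ whose width does not
depend on $Q$, we have $M_Bf\ge\lambda^{-1}\max_j\tilde g_j$ on $Q$. For large
$Q$, we conclude that
\[
 |\{M_Bf>1\}|\ge\frac{c'}{2}J\,\|f\|_1 .
\]
Given $A$, the choice $J=\lfloor\frac1{17}\log_2\log A\rfloor$ finishes the
proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ald}
J.~M. Aldaz.
The weak type $(1,1)$ bounds for the maximal function associated to cubes grow
to infinity with the dimension.
\emph{Ann. of Math.}, 173:1013--1023, 2011.

\bibitem{bou}
J.~Bourgain.
On the $L^p$-bounds for maximal functions associated to convex bodies in $\R^n$.
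\emph{Israel J. Math.}, 54:257--265, 1986.

\bibitem{cube}
J.~Bourgain.
On the Hardy--Littlewood maximal function for the cube.
\emph{Israel J. Math.}, 203:275--293, 2014.

\bibitem{car}
A.~Carbery.
An almost-orthogonality principle with applications to maximal functions
associated to convex bodies.
\emph{Bull. Amer. Math. Soc.}, 14:269--273, 1986.

\bibitem{co}
R.~V. Chacon and D.~S. Ornstein.
A general ergodic theorem.
\emph{Illinois J. Math.}, 4:153--160, 1960.

\bibitem{ms}
M.~T. Men\'arguez and F.~Soria.
On the maximal operator associated to a convex body in $\R^n$.
\emph{Collect. Math.}, 43:243--251, 1992.

\bibitem{mnsw}
M.~Mirek, J.~Niksi\'nski, T.~Z. Szarek, and B.~Wr\'obel.
Dimension-free bounds for Hardy--Littlewood maximal functions over unconditional
convex bodies, 2026. arXiv:2612.25621.

\bibitem{mue}
D.~M\"uller.
A geometric bound for maximal functions associated to convex bodies.
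\emph{Pacific J. Math.}, 142:297--312, 1990.

\bibitem{nt}
A.~Naor and T.~Tao.
Random martingales and localization of maximal inequalities.
\emph{J. Funct. Anal.}, 259:731--779, 2010.

\bibitem{oss}
Y.~Ouyang, D.~Spector, and C.~B. Stockdale.
A dimension-free weak-type $(1,1)$ bound for the vector Riesz transform.
Preprint, 2026.

\bibitem{stw}
A.~Seeger, T.~Tao, and J.~Wright.
Singular maximal functions and Radon transforms near $L^1$.
\emph{Amer. J. Math.}, 126:607--647, 2004.

\bibitem{sps}
D.~Spector and C.~B. Stockdale.
The weak-type $(1,1)$ bound for the Hardy--Littlewood maximal function is
$O(\sqrt n\log n)$, 2026. arXiv:2609.05377.

\bibitem{ss}
E.~M. Stein and J.-O. Str\"omberg.
Behavior of maximal functions in $\R^n$ for large $n$.
\emph{Ark. Mat.}, 21:259--269, 1983.

\bibitem{wang}
Z.~Wang.
The Lebesgue differentiation theorem under renorming in infinite dimensions,
2026. arXiv:2612.20851.

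\end{thebibliography}
\end{document}
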